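# Prevalence of robust tangencies at the first bifurcation of the Hénon family

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the strongly dissipative Hénon family just after the parameter $a^*$ at which its horseshoe is destroyed. We show that the parameters with a robust homoclinic tangency have positive lower density at $a^*$. The same holds for every unfolding of an internal tangency of a horseshoe of dimension greater than one in a dissipative homoclinic class. The main step is a version of the Moreira–Yoccoz theorem for individual horseshoes, in which a measure rigidity argument replaces random perturbations.

## 1. Introduction

When a family of surface diffeomorphisms loses hyperbolicity through a tangency, many kinds of dynamics appear nearby. Palis proposed to compare them by their Lebesgue density. A property is *prevalent* at $a^*$ if
$$\liminf_{\varepsilon\to0}\frac1\varepsilon\,\mathrm{Leb}\{a\in[a^*-\varepsilon,a^*+\varepsilon]: f_a\text{ has the property}\}>0 .$$

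All families in this paper are $C^\infty$. A *horseshoe* is an infinite, totally disconnected, transitive, locally maximal hyperbolic set. A diffeomorphism has a *robust tangency* if it has a horseshoe whose stable and unstable laminations are tangent somewhere, and remain so after every $C^3$-small perturbation.

We say that $\{f_a\}$ *unfolds a tangency* of a horseshoe $\Lambda$ of $f_0$ if there are periodic points $P,Q\in\Lambda$, possibly equal, such that $W^u(P)$ and $W^s(Q)$ have a quadratic tangency $\zeta$ and move there with nonzero relative speed. Iterates of the local invariant manifolds of $\Lambda$ near $P$ and $Q$ then form two laminations near $\zeta$.

Newhouse [N] found intervals of robust tangencies near every dissipative homoclinic tangency. Their density depends on the dimension. If $\dim_H\Lambda<1$, the two laminations are tangent only for a null set of parameters, and this underlies the prevalence of hyperbolicity proved by Palis and Takens [PT1]. If $\dim_H\Lambda>1$, Palis and Yoccoz [PY1] showed that tangencies have positive upper density in typical families. Moreira and Yoccoz [MY1, MY2] then proved that robust tangencies are prevalent for an open and dense set of $f_0$.

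That set is produced by a random perturbation with many parameters, so the theorem does not decide the question for a given family. The criteria of [N, M] apply to given families, but they require conditions of thickness type.

The basic example of a given family is the Hénon family
$$f_{a,b}(x,y)=(a-x^2-by,\;x).$$
For small $b\neq0$ there is a first bifurcation parameter $a^*=a^*(b)$. The map is a horseshoe for $a>a^*$, and at $a^*$ the family unfolds a quadratic tangency between invariant manifolds of its fixed points [BS1, BS2, CLR, T2]. Takahasi described the dynamics at most nearby parameters.

**Theorem 1** ([T1, T2]). *For small $b\ne0$ there is a set $\Delta$ of full density at $a^*$ from the left with the following properties. For $a\in\Delta$, Lebesgue almost every orbit escapes, and the Lyapunov exponents of all ergodic measures are uniformly bounded away from zero.*

He asked how hyperbolic these maps are, and expected all or most of them to be non-hyperbolic [T2]. We show that a positive proportion of them are robustly non-hyperbolic.

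**Theorem A.** *For every sufficiently small $b\neq0$,*
$$\liminf_{\varepsilon\to0}\frac1\varepsilon\,\mathrm{Leb}\{a\in\Delta\cap[a^*-\varepsilon,a^*]: f_{a,b}\text{ has a robust tangency}\}>0 .$$

This is a case of a general theorem. Call the tangency $\zeta$ *internal* if each of the two arcs through $\zeta$ meets other leaves of the opposite lamination arbitrarily near $\zeta$. This is the situation studied in [Ri, CLR, T1].

**Theorem B.** *Let $\Lambda$ be a horseshoe of $f_0$ with $\dim_H\Lambda>1$, and let $|\det Df_0|<1$ on its homoclinic class. If $\{f_a\}$ unfolds an internal tangency of $\Lambda$, then robust tangencies are prevalent at $a=0$.*

No further genericity is needed, because an internal tangency forces the invariant line fields to be irregular. Call a horseshoe *rough* if:

- **(R1)** on some compact unstable arc, $E^s|\Lambda$ is not the restriction of a $C^\infty$ line field;
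- **(R2)** on some compact stable arc, the derivative of $E^u|\Lambda$ along the arc is not Lipschitz;
- **(R3)** there is no integer $k$ such that the multipliers of all periodic orbits satisfy $|\lambda^s|\,|\lambda^u|^k=1$.

**Theorem C.** *Let $\Lambda$ be a rough horseshoe of $f_0$ with $\dim_H\Lambda>1$ and $|\det Df_0|<1$ on $\Lambda$. If $\{f_a\}$ unfolds any tangency $\zeta$ of $\Lambda$, then robust tangencies are prevalent at $a=0$. Moreover, almost every small parameter at which the two laminations are tangent near $\zeta$ has a robust tangency.*

We do not treat area-preserving maps, and we do not decide whether hyperbolicity is also prevalent at $a^*$.

The limit geometries and the recurrent compact set below come from [MY1]. The iteration of Marstrand's argument follows ideas of Moreira and of Peres and Shmerkin [PS]. The description of a line field by a function modulo polynomials is modelled on the templates of Tsujii and Zhang [TZ]. The rigidity step adapts Ratner's shearing argument [Ra], in the recurrence form used by Lindenstrauss [L].

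## 2. Ideas and organization of the proofs

Theorem C reduces to showing that the sum of two Cantor sets stably contains an interval.

*Step 1.* Given $t$, we follow the pairs of cylinders whose sum passes near $t$, and record the relative position of $t$ in each pair. If these positions are equidistributed, the number of pairs grows at the next step, because the dimension exceeds one.

*Step 2.* Conversely, we show that a long period of growth forces equidistribution. Growth produces pairs of cylinders with nearly equal shapes. By roughness the shapes differ in a controlled way, and the difference makes the distribution of positions invariant under small translations.

Thus growth, once established, continues forever. We now state the outcome precisely. Write $f=f_0$.

Fix a fine Markov partition of $\Lambda$, with smooth charts $I\times I$, $I=[-1,1]$, between which $f$ is affine-like (see [PY2]). A *past* is an admissible left-infinite sequence $\theta$. It determines a local unstable leaf $W_\theta$, the graph of a function $\gamma_\theta$ on $I$. A *future* $\omega$ following $\theta$ determines a point of $\Lambda\cap W_\theta$.

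If the word $u$ follows $\theta$, then $f^{-|u|}$ maps $W_{\theta u}$ into $W_\theta$ and acts on abscissas by a contraction $\phi_{\theta,u}$. The rescaled compositions of these contractions along $\theta$ converge to a smooth embedding $\psi_\theta:I\to\mathbb R$. It depends continuously on $\theta$ and satisfies
$$\psi_\theta(0)=0,\qquad \psi_\theta'(0)=1,\qquad \psi_\theta\circ\phi_{\theta,u}=A_{\theta,u}\circ\psi_{\theta u},$$
where $A_{\theta,u}(\xi)=p_\theta(u)+r_\theta(u)\xi$ is affine. Let $x_\theta(\omega)$ be the image under $\psi_\theta$ of the abscissa of the point $(\theta,\omega)$. Then $x_\theta(u\omega)=A_{\theta,u}(x_{\theta u}(\omega))$. A hat marks the corresponding objects for $f^{-1}$.

An *alphabet* $\mathcal A$ is a finite set of admissible loops of equal length at a fixed symbol. Its elements are called *blocks*, and they can be concatenated freely. Once an alphabet is fixed, words, pasts and futures are made of its blocks.

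A function $X$ on $\mathcal A^{\mathbb N}$ is an *$\eta$-copy* of $x_\theta$ if there are invertible affine maps $B_u$, with $B_\emptyset=\mathrm{id}$, such that
$$|B_u^{-1}X(u\omega)-x_{\theta u}(\omega)|\le\eta\qquad\text{for all }u,\omega .$$

Given alphabets $\mathcal A,\hat{\mathcal A}$, fix $c_0>0$ smaller than the moduli of the ratios $r,\hat r$ of all blocks, and with $c_0(\sup|\psi_\theta|+\sup|\hat\psi_{\hat\theta}|)\le1/8$. Let $Z$ be the compact space of *states*
$$z=(\theta,\hat\theta,s,\hat s),\qquad c_0^2\le|s|,|\hat s|\le c_0 .$$

**Proposition 2.1.** *For $\Lambda$ as in Theorem C there are alphabets $\mathcal A,\hat{\mathcal A}$ and $\eta>0$ with the following property. For every $z\in Z$ there is an interval of length $\eta$ in $[-1,1]$ that lies in the range of $sX+\hat s\hat X$ for all $\eta$-copies $X$ of $x_\theta$ and $\hat X$ of $\hat x_{\hat\theta}$.*

*Proof of Theorem C.* We use the standard description of an unfolding [PT2, Chapter 6 and Appendix 1]. For diffeomorphisms $C^3$-close to $f$, the two laminations near $\zeta$ extend to foliations with $C^{1+\alpha}$ tangent fields, which vary continuously. They are tangent along a curve transverse to both. The laminations cut this curve in two Cantor sets, and each common point of these sets is a tangency.

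Let $\mathcal T$ be the set of small parameters at which the two sets meet. Fix $a_0\in\mathcal T$ and a small $\varepsilon$. In each Cantor set choose a cylinder of size comparable to $\varepsilon$, within $\varepsilon$ of a common point, whose word ends with a large fixed number of blocks. By appending blocks we arrange that the two sizes, in a suitable unit comparable to $\varepsilon$, define a state $z$. For $|a-a_0|=O(\varepsilon)$ we have three facts.

1. By bounded distortion, the Cantor sets of $\mathcal A$ and $\hat{\mathcal A}$ in these cylinders are affine images of $\eta/2$-copies of $x_\theta$ and $\hat x_{\hat\theta}$.
2. Their sizes change by a factor $1+o(1)$. Indeed, the words have length $O(|\log\varepsilon|)$, and the derivative at each step is Hölder in $a$.
3. Their relative position changes by $v(a-a_0)+o(\varepsilon)$, with $|v|$ bounded above and away from zero. Indeed, the leaves are $C^1$ in $a$, with velocities continuous in the leaf.

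Proposition 2.1 gives an interval of parameters of length comparable to $\varepsilon$, within $O(\varepsilon)$ of $a_0$, on which the two sets meet. After shrinking this interval by half, they also meet for all nearby diffeomorphisms. The constants do not depend on $a_0$ or $\varepsilon$.

Taking $a_0=0$ proves prevalence. The non-robust part of $\mathcal T$ has no density point, so it is null. ∎

Section 3 proves Proposition 2.1. Section 4 deduces Theorems B and A.

## 3. Proof of Proposition 2.1

### 3.1. Comparing two leaves

For pasts $\theta,\theta^*$ with the same last symbol, put
$$\delta=\gamma_{\theta^*}(0)-\gamma_\theta(0),\qquad g=\psi_{\theta^*}\circ\psi_\theta^{-1}.$$
For a symbol or block $e$, the mean value theorem gives
$$\gamma_{\theta^*e}-\gamma_{\theta e}=m\cdot(\gamma_{\theta^*}-\gamma_\theta)\circ\phi_{\theta,e},$$
where $\log|m|$ is bounded in every $C^j$ norm and converges as $\theta^*\to\theta$. Iterate this from the last place where the two pasts differ. It follows that $\gamma_{\theta^*}-\gamma_\theta$ and $\phi_{\theta^*,e}-\phi_{\theta,e}$ are $O(\delta)$ in every $C^j$ norm. It also follows that $(\gamma_{\theta^*}-\gamma_\theta)/\delta$ tends to a smooth positive function $n_\theta$ as $\delta\to0$, uniformly in $\theta$.

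Let $\partial_\xi$ be the unit tangent field of $W_\theta$ in the coordinate $\psi_\theta$. Modulo $\partial_\xi$, the map $Df^{|u|}$ sends $n_\theta\partial_y$ to a constant multiple $\mu_\theta(u)\,n_{\theta u}\partial_y$. Appending $u$ to both pasts multiplies $|\delta|$ by a factor comparable to $|\mu_\theta(u)|$. Appending $e$ replaces $g$ by
$$A_{\theta^*,e}^{-1}\circ g\circ A_{\theta,e}+O(\delta)\qquad\text{in every }C^j\text{ norm}.\tag{1}$$

Define the slope $S_\theta(\omega)$ by requiring that $S_\theta\partial_\xi+n_\theta\partial_y$ span $E^s$. Sliding along stable leaves gives, uniformly,
$$x_{\theta^*}=g\circ x_\theta+\delta S_\theta+o(\delta).\tag{2}$$
Invariance of $E^s$ gives $S_\theta(e\omega)=r\mu\,S_{\theta e}(\omega)+c_{\theta,e}(x_{\theta e}(\omega))$. Here $c_{\theta,e}$ is smooth, $r=r_\theta(e)$ and $\mu=\mu_\theta(e)$.

Let $\mathcal P_k$ be the space of polynomials of degree at most $k$. The next lemma applies both to all admissible words and to the words of an alphabet. Throughout, $\tau$ denotes a constant less than one.

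**Lemma 3.1.** *Suppose that*
$$|r_\theta(u)|^k\le C\tau^{|u|}|\mu_\theta(u)|.\tag{3}$$

(a) *There is a continuous family of smooth functions $\varphi_\theta$, unique modulo $\mathcal P_k$, such that $T_\theta=S_\theta+\varphi_\theta\circ x_\theta$ satisfies*
$$T_\theta(u\omega)=R_{\theta,u}(x_\theta(u\omega))+r_\theta(u)\mu_\theta(u)\,T_{\theta u}(\omega),\qquad R_{\theta,u}\in\mathcal P_k .$$

(b) *$\|g^{(k+1)}\|_\infty\le C|\delta|$.*

*Proof.* The requirement in (a) is
$$\varphi_{\theta e}^{(k+1)}=\frac{c_{\theta,e}^{(k+1)}}{r\mu}+\frac{r^k}{\mu}\,\varphi_\theta^{(k+1)}\circ A_{\theta,e}.$$
By (3), iteration into the past gives a unique bounded solution, and the series converges with all its derivatives.

For (b), differentiate (1) $k+1$ times and iterate along the common part of the two pasts. An error made before a terminal word $u$ has size $O(\delta/\mu(u))$, and it is multiplied by $O(r(u)^k)$. By (3) these terms sum to $O(\delta)$. ∎

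We say that the words have *order $k$* if, in addition to (3),
$$|\mu_\theta(u)|\le C\tau^{|u|}|r_\theta(u)|^{k-1}.\tag{4}$$
Then $R_{\theta,u}$ converges, as $u$ runs through the prefixes of $\omega$, to a polynomial $J_\theta(\omega)\in\mathcal P_k$. It is continuous in $(\theta,\omega)$, and
$$J_\theta(u\omega)=R_{\theta,u}+r_\theta(u)\mu_\theta(u)\,J_{\theta u}(\omega)\circ A_{\theta,u}^{-1}.\tag{5}$$
Regard $T_\theta$ as a function on the Cantor set of values of $x_\theta$. By (4) and (5), $J_\theta(\omega)$ is its Taylor polynomial at $x=x_\theta(\omega)$, with remainder $o(|\xi-x|^k)$.

Since $f$ contracts area, the words of $f^{-1}$ have order 1. In particular the derivative in (R2) exists. For the same reason, any order for $f$ is at least 2.

### 3.2. Choice of the alphabets

**Lemma 3.2.** *There are alphabets $\mathcal A,\hat{\mathcal A}$ such that:*

(a) *the dimensions of their Cantor sets have sum $D>1$;*

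(b) *$\mathcal A$ has some order $k\geq2$;*

(c) *for all pasts, both $J_\theta$ and the slope of $\hat J_{\hat\theta}$ are non-constant functions of the future.*

*Proof.* Choose $k_1$ so large that (3) holds for all admissible words. Consider the pasts for which the resulting $T_\theta$ agrees with an element of $\mathcal P_{k_1}$. They form a closed set, invariant under appending symbols. By transitivity this set is empty or everything, and by (R1) it is empty. By compactness there is $\ell$ such that no $T_\theta$ agrees with an element of $\mathcal P_{k_1}$ on a set meeting all cylinders of length $\ell$. In the same way, (R2) lets us assume that the slope of $\hat J_{\hat\theta}$ is non-constant on every such set.

Let $\hat{\mathcal A}$ consist of all loops of a suitable large length. Form each block of $\mathcal A$ from an arbitrary prefix of length $\ell$, a long word typical for the measure of maximal unstable dimension, and bounded connecting words. The ratios $\log|\mu|/\log|r|$ of these blocks are nearly equal. If their limit is an integer, we also insert a small fixed proportion of a periodic word with a different ratio, which exists by (R3). This gives (b). The Shannon–McMillan–Breiman theorem gives (a).

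We may assume $k\le k_1$. By uniqueness in Lemma 3.1(a), the functions $T_\theta$ for $k$ and for $k_1$ differ by elements of $\mathcal P_{k_1}$. If $J_\theta$ were constant, $T_\theta$ would be a polynomial on the Cantor set of $\mathcal A$. The choice of $\ell$ excludes this, and it gives the assertion about $\hat J$ as well. ∎

We fix these alphabets. The next lemma allows us to adjust the relative size of two cylinders.

**Lemma 3.3.** *Given $\eta',C'>0$ and two words, there are finitely many pairs $(u,\hat u)$ ending with these words such that, for all pasts, the numbers $\log|r_\theta(u)/\hat r_{\hat\theta}(\hat u)|$ are $\eta'$-dense in $[-C',C']$.*

*Proof.* We work with $\hat{\mathcal A}$ and omit the hats. Put $\lambda_\theta=\log|r_\theta|$. Lemma 3.1(b) gives $\|g-\mathrm{id}\|_{C^2}=O(\delta)$. By (1), $\lambda_{\theta^*}(u)-\lambda_\theta(u)=O(\delta)$ uniformly in $u$.

Apply (2) to two futures that separate immediately after $u$. For fixed $u$ and a point $x$ of its cylinder, we obtain
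$$\lambda_{\theta^*}(u)-\lambda_\theta(u)=g'(x)-1+\delta S_\theta'(x)+O(\delta\mu_\theta(u))+o(\delta).$$
On the cylinder of a long word $w$, the derivative $S_\theta'$ varies by at least a constant times $|\mu_\theta(w)|$, by (5) and Lemma 3.2(c). The function $g'/\delta$ varies there only by $O(r_\theta(w))$, which is much smaller. Hence $w$ has extensions $u_1,u_2$ such that
$$\Theta=(\lambda_{\theta^*}-\lambda_\theta)(u_1c)-(\lambda_{\theta^*}-\lambda_\theta)(u_2c)$$
has modulus comparable to $|\delta|$, for all small $\delta$ and all words $c$.

Fix $\theta^*$ with $0<|\delta|\ll\eta'$. Let $\alpha,\alpha^*$ be very long terminal segments of $\theta,\theta^*$, and let $c$ be a very long word with the prescribed ending. Set
$$v_0=\alpha u_1c\,\alpha^*u_2c,\qquad v_1=\alpha^*u_1c\,\alpha u_2c .$$
After any past, the values of $\lambda$ on $c\,v_0^{N-i}v_1^i$ are monotone in $i$, with steps comparable to $|\delta|$. For large $N$ they cross an interval much longer than $C'$. Pair these words with one word of $\mathcal A$ that has the prescribed ending and whose logarithmic size lies near the middle of that interval. ∎

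### 3.3. Selecting pairs of cylinders

For a state $z$ put $\Pi_z=s\,x_\theta+\hat s\,\hat x_{\hat\theta}$, a function on $\mathcal A^{\mathbb N}\times\hat{\mathcal A}^{\mathbb N}$. Given $\rho>0$ and a pair of words $e=(u,\hat u)$, put
$$ze=\Big(\theta u,\ \hat\theta\hat u,\ \frac{s\,r_\theta(u)}\rho,\ \frac{\hat s\,\hat r_{\hat\theta}(\hat u)}\rho\Big),\qquad p_z(e)=s\,p_\theta(u)+\hat s\,\hat p_{\hat\theta}(\hat u).$$
Then $\Pi_z(e\,\cdot)=p_z(e)+\rho\,\Pi_{ze}$, and $|\Pi_z|,|p_z|\le1/8$. Two pairs are *separated* at $z$ if their first cylinders have disjoint $J_\theta$-images and their second cylinders have disjoint $\hat J_{\hat\theta}$-images.

**Lemma 3.4.** *There is $\kappa>0$ such that, for every small $\epsilon>0$, there are arbitrarily small $\rho$ with the following property. Each $z\in Z$ has a finite set $\mathcal D$ of pairs such that:*

(a) *$c_0^2<|s|,|\hat s|<c_0$ in the state $ze$, for all $e\in\mathcal D$;*

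(b) *$\#\mathcal D\geq\rho^{-1-\kappa+\epsilon}$;*

(c) *every closed interval of length $2\rho$ contains $p_z(e)$ for at most $\rho^{-\kappa-\epsilon}$ pairs $e\in\mathcal D$, and any two of these are separated.*

*Proof.* Give each Cantor set its Gibbs measure of maximal dimension. By Lemma 3.2(c) and compactness, every past has two extensions of a fixed length whose $J$-images are a definite distance apart. Apply this repeatedly, using (5). It shows that the $J_\theta$-preimage of any ball of radius $\varsigma$ has measure $O(\varsigma^{\kappa_1})$, for some $\kappa_1>0$. The same holds for $\hat J$.

*A reference tree.* Fix reference pasts and a small $\varrho>0$. The nodes of generation $j$ are the pairs of minimal words with $|r|,|\hat r|\le\varrho^j$. Each has about $\varrho^{-D}$ children, up to a bounded factor. For $\sigma\in[1,2]$, call two children of such a node *close* if their images under $\sigma x+\hat x$, or under $-\sigma x+\hat x$, are within $10\varrho^{j+1}$. Call them *linked* if their $J$-images or their $\hat J$-images, computed with the pasts of the node, are within $\varrho$.

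By (4) and (5) these images have diameter at most a positive power of $\varrho$. So the proportion of children linked to a given one is $O(\varrho^{\kappa_0})$, for some $\kappa_0\in(0,1)$. Put $3\kappa=\kappa_0(D-1)/D$.

Two children at distance $\varsigma\varrho^j$, with $\varsigma\geq\varrho$, are close for a set of $\sigma$ of measure $O(\varrho/\varsigma)$. There are $O((\varsigma/\varrho)^D)$ children within that distance of a given one. Summing over dyadic $\varsigma$, we find that on average over $\sigma$ a child has $O(\varrho^{1-D})$ close siblings, of which $O(\varrho^{1-D+3\kappa})$ are linked to it.

Call a child *regular* if these two numbers are at most $\varrho^{1-D-\epsilon}$ and $\varrho^{1-D+2\kappa}$. Take $\varrho$ small. By Markov's inequality and Fubini's theorem, for every $M$ there is a value $\sigma$ such that the paths of length $M$ with at most $\epsilon M$ irregular steps carry at least half of the mass. Fix this $\sigma$.

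*Random selection.* At each node, independently, do the following. With probability $1/2$, keep a single child chosen uniformly. Otherwise mark each child independently with probability $q=\varrho^{D-1-\kappa}$. Keep a marked child if it has fewer than $4\varrho^{-\kappa-\epsilon}$ marked close siblings and none of them is linked to it.

Every child is kept with probability at least $\varrho^3$, and a regular child with probability at least $q/4$. So some outcome has at least
$$\mathrm{const}\cdot\varrho^{-DM}(q/4)^M\varrho^{3\epsilon M}\geq\varrho^{-(1+\kappa-5\epsilon)M}$$
surviving paths, for large $M$. At each node, a family of pairwise close surviving children has at most $5\varrho^{-\kappa-\epsilon}$ members, and no two of them are linked.

*Transfer to $z$.* By Lemma 3.3, a pair of words of length bounded independently of $M$ leads from $z$ to pasts as near the reference pasts as we wish, with a size ratio as near $\pm\sigma$ as we wish. Attach the surviving tree there. By bounded distortion, at every node the rescaled projection and the functions $J,\hat J$ differ from the reference ones by less than $\varrho/10$.

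Take $\rho=c\varrho^M$, with a small $c$ independent of $M$. Extend each path by boundedly many blocks to obtain (a). If two paths have $p_z$-values within $2\rho$, then at the node where they part their children are close, and hence not linked. Thus the paths are separated, and at most $(5\varrho^{-\kappa-\epsilon})^M$ paths have values in one interval of length $2\rho$. Take $M$ large and rename $\epsilon$. ∎

### 3.4. Growth and a recurrent set

We shall choose $\epsilon$ small and then $\rho$ small. Put
$$L=\log(1/\rho),\qquad \Gamma=\rho^{-\kappa-\epsilon},\qquad G=\rho^{-\kappa+2\epsilon}.$$

The conclusions of Lemma 3.4 are open in $z$. Choose a finite partition of unity $\{\chi_i\}$ on $Z$ and sets $\mathcal D_i$ such that $\mathcal D_i$ works on the support of $\chi_i$. We can take $\chi_i$ locally constant in the pasts and Lipschitz in $(s,\hat s)$, with each point in at most four supports.

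The elements of $\bigcup\mathcal D_i$ are called *letters*. A letter $e$ is *allowed* at $z$ if $e\in\mathcal D_i$ and $z\in\operatorname{supp}\chi_i$ for some $i$. Its *weight* is $\chi_z(e)=\sum_{i:\,e\in\mathcal D_i}\chi_i(z)\le1$. Define an operator on measures on $Z\times\mathbb R$ by
$$\mathcal L\,\delta_{(z,t)}=\sum_e\chi_z(e)\,\delta_{(ze,\ (t-p_z(e))/\rho)} .$$
Its atoms are the *children* of $(z,t)$.

Fix a continuous $\Phi:\mathbb R\to[0,1]$, equal to 1 on $[-\frac12,\frac12]$ and supported in $[-1,1]$. Write $|\nu|=\int\Phi(t)\,d\nu$. The ancestors of a point with $|t|\le1$ have $|t|\le\frac12$. By Lemma 3.4(b),
$$|\mathcal L\nu|\geq4G|\nu|\qquad\text{if $\nu$ is invariant under translations of }t.\tag{6}$$

**Proposition 3.5.** *There is $n$ such that every finite measure $\nu$ with*
$$|\mathcal L^j\nu|\le G^{j-n}|\mathcal L^n\nu|\qquad(0\le j\le n)$$
*satisfies $|\mathcal L^{n+1}\nu|\geq2G|\mathcal L^n\nu|$.*

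*Proof of Proposition 2.1, assuming Proposition 3.5.* Take $N\gg n$ and put $F(z,t)=|\mathcal L^N\delta_{(z,t)}|$. This function is continuous and vanishes for $|t|>\frac12$. Let
$$\mathcal R=\{F\geq(3G/2)^N\}.$$
By (6), $\int F(z,t)\,dt\geq(4G)^N$. So every fibre of $\mathcal R$ over $Z$ contains an interval of a fixed length.

Let $(z,t)\in\mathcal R$ and $m_j=|\mathcal L^j\delta_{(z,t)}|$. Since $N\gg n$, the maximum of $G^{-j}m_j$ over $j\le N$ is attained at some $j_0\geq n$. Applying Proposition 3.5 inductively gives $m_{j+1}\geq2Gm_j$ for all $j\geq j_0$. Therefore some proper descendant has $F>(3G/2)^N$. Otherwise we would have $m_{j+N}\le(3G/2)^Nm_j$ for all $j\geq1$.

By compactness, each point of $\mathcal R$ has a descendant at bounded depth which lies in $\mathcal R$ together with a neighbourhood of fixed size.

Now let $X,\hat X$ be $\eta$-copies. On the cylinders of that descendant they are affine images of $\eta$-copies, and the affine maps are within $O(\eta)$ of $A_{\theta,u}$ and $\hat A_{\hat\theta,\hat u}$. For small $\eta$, the equation $sX+\hat s\hat X=t$ on these cylinders is therefore an equation of the same kind, for another point of $\mathcal R$. Repeating this gives nested cylinders, and their common point solves the equation. ∎

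### 3.5. Nearby states

Define $\iota:Z\to\mathbb R^{k+2}$ by
$$\iota(z)=\big(\gamma_\theta(0),\ \hat\gamma_{\hat\theta}(0),\ \psi_\theta''(0),\dots,\psi_\theta^{(k)}(0),\ s/\hat s\big).$$
For two states put
$$d(z,z^*)=|\iota(z)-\iota(z^*)|,\qquad \Xi=\frac{\hat s}{\hat s^*}\,\Pi_{z^*}-\Pi_z .$$

Consider a tree of infinite sequences of letters allowed from $z$, in which every node has a descendant with at least five children. Its branches define a subset of $\mathcal A^{\mathbb N}\times\hat{\mathcal A}^{\mathbb N}$. If $\Pi_z$ is constant on this subset, we call it a *thick slice* of $z$.

**Lemma 3.6.** (a) *We have $|\Xi|\le Cd(z,z^*)$. Appending the same words to both states multiplies each of the ratios $s^*/s$ and $\hat s^*/\hat s$ by $1+O(d(z,z^*))$. For every letter, $d(ze,z^*e)\geq\rho^{C_0}d(z,z^*)$. The constants do not depend on $\epsilon$ or $\rho$.*

(b) *Let $z_n,z_n^*\to z$, with $d_n=d(z_n,z_n^*)>0$. Then a subsequence of $\Xi_n/d_n$ converges uniformly, and the limit is non-constant on every thick slice of $z$.*

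*Proof.* By Lemma 3.1(b), the quantity $|\delta|+\|g-\mathrm{id}\|_{C^{k+1}}$ is comparable to the distance between the $\theta$-coordinates of $\iota$. By (1), appending one block changes this quantity by a bounded factor, and appending $u$ multiplies it by at most $C\tau^{|u|}$. It also bounds, up to a constant, the difference between the ratios $r$ of the next block. The same holds with hats. A letter has $O(L)$ blocks, so (a) follows from these facts and (2).

For (b), formula (2) and the Arzelà–Ascoli theorem give a limit of the form
$$\Psi(x_\theta)+c\,T_\theta+\hat\Psi(\hat x_{\hat\theta})+\hat c\,\hat T_{\hat\theta},\qquad \Psi\in C^{k,1},\quad\hat\Psi\in C^{1,1}.$$
By Lemma 3.1(b), $\hat c=0$ implies $\hat\Psi=0$. If also $c=0$, then $\Psi$ is a non-constant polynomial, because $d_n$ then measures its coefficients.

Suppose that the limit is constant on a thick slice $E$. Among five children of a node, two belong to the same $\mathcal D_i$. By Lemma 3.4(c) they are separated, and by compactness the separation is uniform. In particular no point of $E$ is isolated. On $E$, the coordinate $\hat x$ is an affine function of $x$, so we may compare Taylor polynomials at the points of $E$.

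Take two points of $E$ in separated children of a node $(u,\hat u)$ of large depth $i$. Both cylinders of this node have size comparable to $\rho^i$.

Suppose $\hat c\neq0$. The first-order Taylor polynomials of $\Psi+cT_\theta+\hat\Psi$ at the two points differ by $O(\rho^{2i})$ on the cylinder, since $k\geq2$. Hence so do the two values of $\hat J_{\hat\theta}$. By (5) and separation, these differ by at least a constant times $|\hat r(\hat u)\hat\mu(\hat u)|$. This is much larger than $\rho^{2i}$ by (3), a contradiction. So $\hat c=0$.

Suppose $c\ne0$. Then the two values of $J_\theta$ are Taylor polynomials of one $C^{k,1}$ function, so they differ by $O(\rho^{(k+1)i})$ on the cylinder. Again (5), separation and (3) give a contradiction.

Finally, a non-constant polynomial cannot be constant on the infinite set $E$. ∎

### 3.6. Proof of Proposition 3.5

Suppose that for each $n$ some measure $\nu_n$ violates the statement. Normalize it by $|\mathcal L^n\nu_n|=1$.

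*The limit measure.* A *history* is a finite or infinite sequence $h=(\dots,z_2,e_2,z_1,e_1,z_0)$ in which $e_j$ is allowed at $z_j$ and $z_{j-1}=z_je_j$. Histories form a compact space $H$, and $\mathcal L$ acts on $H\times\mathbb R$ by appending letters.

A point with $|t|\le\rho^{-i}/4$ has its $i$-th ancestor in $\{|t|\le\frac12\}$. So the hypothesis on $\nu_n$ bounds the mass of $\mathcal L^{n-j}\nu_n$ on $\{|t|\le R\}$ by a power of $R$, for fixed $j,R$ and large $n$. Along a subsequence these measures converge vaguely to measures $m_j$. Writing $m=m_0$, we have
$$m=\mathcal L^jm_j,\qquad|m|=1,\qquad|m_j|\le G^{-j},\qquad|\mathcal Lm|\le2G .$$

Disintegrate $m$ over $H$ into measures $m_h$ on $\mathbb R$. Normalize them by $\int(1+|t|)^{-q}dm_h=1$, with $q$ fixed and large. The translations that preserve $m_h$ up to a scalar form a closed subgroup of $\mathbb R$. If this subgroup is $\mathbb R$, then $m_h$ has an exponential density, and the normalization forces that density to be constant.

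If this held for almost every point of $H\times[-1,1]$, then (6) would give $|\mathcal Lm|\geq4G$. So there are $\epsilon_1\in(0,\frac12)$ and a compact set $B\subset H$ such that:

- $\Omega=B\times[-1,1]$ has positive measure;
- for $h\in B$, no nonzero translation of size at most $\epsilon_1$ preserves $m_h$ up to a scalar.

We derive a contradiction. Let $\mathbb P$ be the normalized restriction of $m$ to $\Omega$.

*Siblings.* Let $\mathcal B_j$ be the $\sigma$-algebra of the $j$-th ancestor. For a sequence $y$ of $j$ letters, let $(h^y,t^y)$ be the point obtained by appending $y$ to the $j$-th ancestor of $(h,t)$. Let $w(y)$ be the product of the weights along $y$. Given $\mathcal B_j$, the sequence $y$ has probability
$$\frac{w(y)\,1_\Omega(h^y,t^y)}{W_j},\qquad W_j=\sum_yw(y)\,1_\Omega(h^y,t^y).$$
The ancestor has law $W_j\,m_j/m(\Omega)$. Hence
$$\mathbb E[1/W_j]\le G^{-j}/m(\Omega).\tag{7}$$

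Since $m=\mathcal L^jm_j$, the measure $m_h$ is proportional to an affine image of the corresponding conditional measure of $m_j$. So there is a set of histories of full measure on which
$$m_{h^y}\text{ is proportional to the translate of }m_h\text{ by }t^y-t,\tag{8}$$
whenever both histories lie in that set. By Lusin's theorem this set contains a compact set $K$ on which $h\mapsto m_h$ is vaguely continuous. We choose $K$ so that
$$\mathcal E=(H\setminus K)\times[-4,4]\qquad\text{satisfies}\qquad m(\mathcal E)\le\epsilon\,m(\Omega).$$

*Most levels branch.* Let $n$ be large. By (7) and Jensen's inequality,
$$\sum_{j=1}^n\mathsf H(e_j\mid\mathcal B_j)=\mathsf H(e_1,\dots,e_n\mid\mathcal B_n)\geq\mathbb E\log W_n\geq n\log G-O(1),\tag{9}$$
where $\mathsf H$ is entropy with respect to $\mathbb P$.

Given $\mathcal B_j$, the letter $e_j$ takes at most $4\Gamma$ values. Call $j$ *slow* for a point if its letter $e_j$ has conditional probability greater than $\Gamma^{-1/2}$. Then
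$$\mathsf H(e_j\mid\mathcal B_j)\le\log(8\Gamma)-\tfrac12\,\mathbb P(j\text{ is slow})\log\Gamma .$$
By (9), the expected number of slow $j\le n$ is $O(\epsilon n/\kappa)$.

Let $\Omega_j$ be the set of points of $\Omega$ for which, for every $M\le j$, at most half of the indices in $(j-M,j]$ are slow. By greedy covering, the number of $j\le n$ for which a point is outside $\Omega_j$ is at most twice its number of slow indices. On $\Omega_j$,
$$\mathbb P(e_j,\dots,e_{j-M+1}\mid\mathcal B_j)\le\Gamma^{-M/4}\qquad(M\le j).\tag{10}$$

Call a point *good at level $j$* if
$$\mathbb P(\Omega_j\mid\mathcal B_j)\geq\frac12,\qquad\sum_yw(y)\,1_{\mathcal E}(h^y,t^y)\le\frac{W_j}{20},\qquad W_j\geq\frac{G^j}n .$$
The middle sum divided by $W_j$ has expectation at most $m(\mathcal E)/m(\Omega)\le\epsilon$. Together with (7) and the bound on slow indices, this gives
$$\sum_{j\le n}\mathbb P(\text{not good at level }j)=O(\epsilon n/\kappa).\tag{11}$$

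*Many levels contain distinct nearby states.* Fix a small $\epsilon_2>0$, depending on $\epsilon_1$ and $\rho$. Let $\mathcal F_j$ be the partition generated by:

- the coordinate $\hat s$ of $z_0$, to precision $\rho^{6\epsilon n}$;
- the letters $e_1,\dots,e_j$;
- for each $i\le j$, the grid cube of side $\epsilon_2\rho^i$ containing $\iota(z_i)$.

By Lemma 3.6(a), each atom of $\mathcal F_{j-1}$ contains at most $\rho^{-C_1}$ atoms of $\mathcal F_j$, where $C_1$ does not depend on $\epsilon$ or $\rho$. By (9), $\mathsf H(\mathcal F_n)\geq n\log G-O(1)$. For small $\epsilon$ it follows that
$$\sum_{7\epsilon n<j\le n}\mathsf H(\mathcal F_j\mid\mathcal F_{j-1})\geq\tfrac12\kappa nL .$$

Call a point *fresh at level $j$* if its $\mathcal F_j$-atom has conditional probability at most $\rho^{\kappa/4}$ in its $\mathcal F_{j-1}$-atom. Each term of the last sum is at most $\log2+\kappa L/4+C_1L\,\mathbb P(\text{fresh})$. Hence the probabilities of being fresh add up to at least $c_1n$, where $c_1=\kappa/(5C_1)$.

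Take $\epsilon$ so small that (11) is less than $c_1n/2$. Then there are $j\in(7\epsilon n,n]$ and an atom of $\mathcal F_{j-1}$ in which the fresh good points have conditional probability at least $c_1/2$. These points meet at least $\frac12c_1\rho^{-\kappa/4}$ atoms of $\mathcal F_j$.

For large $j$, the cube containing $\iota(z_{j-1})$ determines long terminal segments of both pasts. The letter $e_j$ is a pair of such segments of length $O(L)$, so it has only $O(L^2)$ possible values. Since $\rho$ is small, two of our good points have the same $e_j$ and non-adjacent cubes at level $j$. Call them $(h,t)$ and $(h^*,t^*)$, labelled so that $W_j\geq W_j^*$. They share their last $j$ letters, and
$$\epsilon_2\rho^j\le d(z_j,z_j^*)\le C\rho^{-C_0-1}\epsilon_2\rho^j .\tag{12}$$

*Shearing.* By Lemma 3.6(a) and the definition of $\mathcal F_j$, the coordinates $s,\hat s$ of $z_j$ and $z_j^*$ differ by $O(\rho^{6\epsilon n})$. They remain this close along every sequence $y$. This has two consequences as $n\to\infty$.

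First, $|w(y)-w^*(y)|=O(n\rho^{6\epsilon n})$. At most $(4\Gamma)^j$ sequences contribute to $W_j$, and $W_j\geq G^j/n$. Since $(4\Gamma/G)^j\le\rho^{-4\epsilon n}$, the total discrepancy of their weights is $o(W_j)$.

Second, let $\Xi$ be the function attached to $z_j,z_j^*$, and let $\Xi(y)$ be its value at any point of the cylinder $y$. For sequences $y,y'$ with $|t^y|,|t^{y'}|\le1$,
$$(t^{*y}-t^{*y'})-(t^y-t^{y'})=\rho^{-j}\big(\Xi(y')-\Xi(y)\big)+o(1).\tag{13}$$
By (12) and Lemma 3.6(a), this has modulus at most $\epsilon_1$ if $\epsilon_2$ is small. Taking for $y'$ the common last $j$ letters, we get $|t^{*y}|\le4$.

Let $Y$ be the set of $y$ such that $(h^y,t^y)\in\Omega_j$, $w^*(y)>0$ and $h^y,h^{*y}\in K$. Both points are good and $W_j\geq W_j^*$. So $Y$ has conditional probability at least $\frac12-\frac1{20}-\frac1{20}-o(1)\geq\frac14$ for the first point.

We claim that the oscillation of $\rho^{-j}\Xi$ on $Y$ tends to zero. Choose any $y,y'\in Y$ for each $n$, and pass to a convergent subsequence. The histories $h^{y'}$ and $h^{*y'}$ have a common limit $h_1\in B\cap K$. The histories $h^y$ and $h^{*y}$ have a common limit $h_2\in K$. By (8) and continuity on $K$, the measure $m_{h_2}$ is proportional to two translates of $m_{h_1}$. The difference of the two translations is the limit of (13). It has size at most $\epsilon_1$ and preserves $m_{h_1}$ up to a scalar, so it vanishes. This proves the claim.

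Finally, let $n\to\infty$ along a subsequence on which $z_j$ converges to a state $z$, the position of the $j$-th ancestor converges, and the normalized conditional measures on $Y$ converge. The limit is a probability measure on infinite sequences of letters allowed from $z$, and $\Pi_z$ is constant on its support. By (10), it gives mass at most $4\Gamma^{-M/4}$ to each cylinder of length $M$. Since $\Gamma^{1/4}>4$, every node of the support has a descendant with at least five children. So the support is a thick slice.

By the claim and (12), the limit of $\Xi/d(z_j,z_j^*)$ is constant on this slice. This contradicts Lemma 3.6(b). ∎

## 4. Internal tangencies and the Hénon family

Theorem B follows from Theorem C and the next proposition.

**Proposition 4.1.** *Under the hypotheses of Theorem B, $\Lambda$ is contained in a rough horseshoe in its homoclinic class.*

*Proof.* Near $\zeta$, the other leaves cross the two arcs transversely, at angles that tend to zero. Any finite set of these crossings lies with $\Lambda$ in a horseshoe. Each of (R1)–(R3) passes to larger horseshoes, so we treat them one at a time.

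(R1) Replace $f$ by an iterate fixing $P$, and apply Lemma 3.1(a) to the periodic word of $P$, with $k$ large. By invariance, the frame and the function $\varphi$ extend smoothly to all of $W^u(P)$. Put the origin at $P$. On the points of any horseshoe containing $\Lambda$, the function $T=S+\varphi$ satisfies
$$T(r\xi)=R(\xi)+r\mu\,T(\xi),\qquad R\in\mathcal P_k,\quad|r|^k<|\mu| .\tag{14}$$

Suppose that $T$ agrees near $0$ with a smooth function. Its Taylor polynomial $T_0\in\mathcal P_k$ also satisfies (14), and it is determined by $\Lambda$. The difference $T-T_0$ is $O(\xi^{k+1})$ and satisfies the homogeneous equation, so it vanishes. But $S$ tends to infinity at the crossings near $\zeta$, where $E^s$ approaches the tangent to $W^u(P)$. A horseshoe containing a crossing close enough to $\zeta$ therefore satisfies (R1).

(R2) On $W^s(Q)$ we have (14) with hats and $k=1$. Differentiating gives
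$$\hat T'(\hat r\xi)=\mathrm{const}+\hat\mu\,\hat T'(\xi),\qquad|\hat r|<|\hat\mu| .$$
If $\hat T'$ is Lipschitz near $0$, it is therefore constant, with a value determined by $\Lambda$.

Near $\zeta$ the unstable lamination of $\Lambda$ is tangent to a $C^1$ line field. The angle between this field and $W^s(Q)$ has a simple zero at $\zeta$, because the tangency is quadratic. So $\hat S'$ tends to infinity at the crossings near $\zeta$. Each crossing is accumulated by other crossings of the same lamination, and these lie in the enlarged horseshoe by local product structure. Thus a horseshoe containing a crossing close enough to $\zeta$ satisfies (R2).

(R3) Suppose $|\lambda^s||\lambda^u|^k=1$ for all periodic orbits of $\Lambda$. Then $k\geq2$, by dissipation. By the closing lemma, the corresponding product of derivatives along any orbit segment of $\Lambda$ is bounded above and away from zero.

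Take a crossing of angle $\alpha$, and a long periodic orbit that passes once very near it and otherwise follows $\Lambda$. Up to bounded factors, the crossing multiplies the unstable multiplier by $\alpha$ and the stable multiplier by $1/\alpha$. So $|\lambda^s||\lambda^u|^k$ is comparable to $\alpha^{k-1}$, and differs from 1 when $\alpha$ is small. ∎

*Proof of Theorem A.* We check the hypotheses of Theorem B for $f=f_{a^*,b}$.

The real map $f$ has entropy $\log2$ [BS2]. By [BLS], all bounded orbits of its complexification are then real. Also by [BLS], the complex invariant manifolds of any two saddles have transverse intersections. These intersections have bounded orbits, so all saddles of $f$ are homoclinically related in the real plane.

*The dimension.* The tangency occurs between a fold with tip at $x=a+O(b)$ and a stable arc at $x=\frac12(1+\sqrt{1+4a})+O(b)$. Hence $a^*=2+O(b)$.

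The substitution $x=-2\cos\vartheta$ conjugates $x\mapsto2-x^2$ to the tent map on $[0,\pi]$. Take $m$ with $2^{-m}$ comparable to $\beta=|b|^{1/10}$. The itineraries without $m$ consecutive visits to the left half form a transitive subshift of finite type, with entropy $\log2-O(\beta)$. Their orbits stay at distance at least a constant times $\beta$ from $0$, $\pi/2$ and $\pi$.

Near these orbits, and in the coordinate $\vartheta$, the recurrence $x_{i+1}=a^*-x_i^2-bx_{i-1}$ is a perturbation of the tent map of $C^1$ size $O(|b|\beta^{-2})$. By the contraction principle, these itineraries define a horseshoe of $f$ with the same entropy and with unstable exponents $\log2+O(\beta)$. Since the Jacobian is $b$, this horseshoe has dimension at least
$$1-O(\beta)+\frac{\log2-O(\beta)}{1+\big|\log|b|\big|},$$
which exceeds 1 for small $b\neq0$. Enlarge it to a horseshoe $\Lambda$ containing both fixed points.

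*The tangency is internal.* Stable leaves of $\Lambda$ accumulate on the stable arc through $\zeta$, and their complexifications converge as well. By Hurwitz's theorem they meet the complexified unstable arc near $\zeta$. These intersections have bounded orbits, so they are real. The same argument applies with the two directions exchanged.

By Theorem B, robust tangencies are prevalent at $a^*$. There are none for $a>a^*$, and $\Delta$ has full density from the left. This proves Theorem A. ∎
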